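\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}

\def\co{\colon\thinspace}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\Der}{{\rm Der}}
\newcommand{\Lie}{{\rm Lie}}
\newcommand{\Sub}{{\rm Sub}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Real}{{\rm Real}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\Spf}{{\rm Spf}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cS}{{\cal S}}
\newcommand{\pow}[1]{\llbracket{#1}\rrbracket}

\title{Structured ring spectra and\\ a converse to Lurie's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

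\begin{document}
\maketitle

\begin{abstract}
We prove a converse to Lurie's realization theorem for $p$-divisible groups. Let $A$ be a $p$-complete even periodic $E_\infty$ ring spectrum of finite height, with $\pi_0A$ regular and $F$-finite modulo $p$. From the $K(1)$-local power operation we construct a divisor in $\Spec(\pi_0A/p)$, and show that $A$ comes from a $p$-divisible group exactly on its complement. The divisor misses the points of maximal height. We also compute the maps between Lurie's spectra and the space of all solutions to his realization problem. When each component of the base has a point of maximal height, the solutions are classified by a third \'etale cohomology group. This group vanishes for an affine base but can be infinite in general.
\end{abstract}

\section{Introduction}

An even periodic ring spectrum carries a formal group, and a basic problem in chromatic homotopy theory is to recover the spectrum from this algebraic object. Landweber's theorem does so in the homotopy category under a flatness hypothesis. Producing an $E_\infty$ ring is harder. The Goerss-Hopkins-Miller theorem \cite{GH} treats universal deformations over perfect fields. Lurie's theorem \cite{Lurie,Davies} treats formal groups that extend to a {\em versal} $p$-divisible group, one which is a universal deformation at every point. It is the source of topological automorphic forms \cite{BL}, and Lawson \cite{Lawson} combined it with Zink's displays to build $E_\infty$ rings from matrices of Witt vectors.

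Two questions remain. The first is whether the $p$-divisible group is needed: its \'etale part has no evident topological meaning, and it could be an artifact of the construction. The second is whether the resulting spectra are determined by their formal groups. Uniqueness is known for Lubin-Tate spectra \cite{GH} and for the sheaf of elliptic cohomology theories \cite{DaviesUnique}, and Lawson and Naumann gave a criterion for existence and uniqueness for truncated Brown-Peterson spectra of height $2$ \cite{LN}. The announced form of Lurie's theorem recorded in \cite{Goerss} and \cite[\S5]{Lawson} asserts that the space of solutions is always connected, but this clause is not part of the theorem proved in \cite{Davies}.

This paper answers both questions at all primes and heights. Let $A$ be a $p$-complete even periodic $E_\infty$ ring of finite height, with $R=\pi_0A$ regular Noetherian and $R/p$ $F$-finite. For instance, $R$ may be the $p$-completion of a smooth algebra over the Witt ring of a perfect field. Write $h-1$ for the rank of $\Omega^1_{R/p}$, $K$ for its determinant, and $\omega$ for $\pi_2A$. The $K(1)$-local power operation is a lift $\varphi$ of Frobenius, defined where the Hasse invariant $v_1$ is invertible. We form
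\[
J=v_1^h\cdot\det(d\varphi/p).
\]
Proposition~\ref{prop:jacobian} shows that $J$ extends to a section of $(\omega^h\otimes K^{-1})^{p-1}$ on all of $\Spec(R/p)$, and that its zero locus is a divisor containing no point of height $h$. Our main result, theorem~\ref{thm:main}, is that {\em $A$ is the spectrum associated to a versal $p$-divisible group if and only if $J$ is nowhere zero}. Thus every such $A$ is given by Lurie's theorem away from a divisor. In particular, near a point of height $h$ a formal group has an $E_\infty$ realization if and only if it extends to a versal $p$-divisible group. The $p$-divisible group is determined by $A$, and theorem~\ref{thm:category} describes the homotopy category of these $E_\infty$ rings in purely algebraic terms.

For the second question, let $\mb G$ be a versal $p$-divisible group on a formal Deligne-Mumford stack $\cX$, and suppose that each component of $\cX$ has a point where $\mb G$ is connected. Theorem~\ref{thm:moduli} shows that the space of all sheaves of $E_\infty$ rings realizing the formal group of $\mb G$ has homotopy groups
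\[
\pi_i=H^{3-i}\bigl(\cX\otimes\mb F_p,\ \underline{\Hom}(\mb G,\mb Q_p/\mb Z_p)\bigr).
\]
For affine $\cX$ the realization is therefore unique. In general the announced connectedness statement is false: example~\ref{ex:exotic} has infinitely many components.

The method is to read the \'etale part of $\mb G$ from the action of power operations on differential forms. We use the theory of these operations due to Ando, Hopkins, Strickland and Rezk \cite{AHS,Strickland,Rezk}, and an obstruction theory of Goerss-Hopkins type; see Balderrama \cite{Balderrama} for a general treatment. At height $1$, the passage from a Frobenius lift with invertible $d\varphi/p$ to canonical coordinates and a $p$-divisible group is classical \cite{Deligne,Mochizuki}, and section~\ref{sec:coords} extends it to all heights. The view of Serre-Tate coordinates as a formal group action appears in work of Howe \cite{Howe}. We do not classify $E_\infty$ structures along the divisor $J=0$.

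The sections are arranged as follows. Section~\ref{sec:versal} recalls versal $p$-divisible groups and Lurie's theorem. Section~\ref{sec:power} recalls power operations and computes the cohomology of modules over them. In section~\ref{sec:coords} we build $p$-divisible groups from power operations at a fixed height, and in section~\ref{sec:maps} we compute spaces of maps out of Lurie's spectra. Section~\ref{sec:jacobian} studies $J$ and proves the converse theorem, and section~\ref{sec:moduli} treats uniqueness.

{\bf Notation}. All ring spectra are $p$-complete $E_\infty$ rings, and ``even periodic'' allows $\omega=\pi_2$ to be a nontrivial line bundle. For such a $B$ we write $B_0=\pi_0B$, $G_B$ for the formal group, and $I_n=(p,v_1,\ldots,v_{n-1})$. A {\em map of formal groups} $\xi=(f,\alpha)$ from $A$ to $B$ is a ring map $f\co A_0\to B_0$ with an isomorphism $\alpha\co f^*G_A\to G_B$. An $\mb F_p$-algebra is $F$-finite if its Frobenius is finite. We use the pro-\'etale topology of \cite{BS}, generated by affine ind-\'etale objects; it has enough $w$-contractible objects, over which all covers split.

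\section{Versal $p$-divisible groups}
\label{sec:versal}

Let $\mb G$ be a $1$-dimensional $p$-divisible group, with formal part $G$ and Serre dual $\mb G^\vee$.

\begin{defn}
The group $\mb G$ on a formal scheme $X$ over $\mb Z_p$ is {\em versal} if, for every nilpotent thickening $S_1\subset S$ of affine schemes on which $p$ is nilpotent and every $x\in X(S_1)$, the extensions of $x$ to $S$ correspond bijectively to isomorphism classes of deformations of $\mb G_x$. A {\em versal pair} $(R,\mb G)$ is a $p$-complete, $p$-torsion-free ring $R$, with $R/p$ regular, Noetherian and $F$-finite, together with a versal $\mb G$ on $\Spf(R)$.
\end{defn}

Such a ring $R$ is formally smooth over $\mb Z_p$, and its completed module of differentials $\widehat\Omega_R$ is finite projective. By Grothendieck-Messing theory \cite{Messing}, a first-order deformation of $\mb G$ is a homomorphism $\omega_{\mb G^\vee}\to\Lie(G)$, naturally for maps of $p$-divisible groups. Hence versality is equivalent to the invertibility of the Kodaira-Spencer map
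\begin{equation}
\label{eq:ks}
\omega\otimes\omega_{\mb G^\vee}\to\widehat\Omega_R.
\end{equation}
This can be tested at closed points. Since $R/p$ is $F$-finite, $\widehat\Omega_R$ commutes with completed localization and with completion at any ideal containing $p$, and so these operations preserve versality.

\begin{thm}[Lurie, {\cite[3.4.1, 6.0.3]{Lurie}}; see \cite{Davies}]
\label{thm:lurie}
A versal pair $(R,\mb G)$ determines an even periodic $E_\infty$ ring $L(R,\mb G)$ with $\pi_0=R$ and formal group $G$, compatibly with \'etale base change. Suppose $B$ carries an oriented $p$-divisible group, whose underlying $p$-divisible group on $B_0$ is identified with $f^*\mb G$ for a ring map $f\co R\to B_0$. Then the resulting map of formal groups is induced by a map $L(R,\mb G)\to B$.
\end{thm}

We will need Serre-Tate theory in the following form \cite{Messing,Katz}. Suppose that $p$ is nilpotent on $S$ and $G$ has constant height. Then $\mb G$ is an extension of $T\otimes\mb Q_p/\mb Z_p$ by $G$, where $T$ is a lisse $\mb Z_p$-sheaf. Such extensions are equivalent to torsors under $\Hom(T,T_pG)$, by taking the torsor of splittings. Write $\widetilde{\mb G}$ for the inverse limit of $\mb G$ along $p$. For $g\co T\to G$, the lifts $\tilde g\co T\to\widetilde G$ form a torsor, and adding it to that of $\mb G$ gives the extension
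\[
\mb G^g=\widetilde{\mb G}/\{t+\tilde g(t)\mid t\in T_p\mb G\}.
\]
If $S_1\subset S$ is a nilpotent thickening, all deformations of $\mb G|_{S_1}$ have the same $\widetilde{\mb G}$, by rigidity. It follows that:
\begin{itemize}
\item[(ST)] the rule $\mb G\mapsto\mb G^g$ is a simply transitive action of the group $\Hom(T,\ker(G(S)\to G(S_1)))$ on the deformations of $\mb G|_{S_1}$ with formal part $G$.
\end{itemize}

\section{Power operations}
\label{sec:power}

\begin{defn}
An even periodic $E_\infty$ ring $B$ is {\em admissible} if $G_B$ is Landweber exact and $I_n$ is the unit ideal for large $n$. It is {\em regular} if $B_0$ is a regular Noetherian ring, $B_0/p$ is $F$-finite, and $G_B$ has finite height at every point of $\Spec(B_0/p)$.
\end{defn}

If $B$ is admissible, then so are its completion at $I_n$ and its $K(n)$-localization, which inverts $v_n$ and then completes at $I_n$. When $B$ is $I_n$-complete we set
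\[
B^o=L_{K(n)}B,\qquad B^c=B^\wedge_{I_{n+1}},\qquad B^\partial=L_{K(n)}B^c.
\]
There is then a fracture square, with a short exact sequence on $\pi_0$:
\begin{equation}
\label{eq:fracture}
B\simeq B^o\times_{B^\partial}B^c,\qquad 0\to B_0\to B^o_0\times B^c_0\to B_0^\partial\to0.
\end{equation}
An affine ind-\'etale $U$ over $\Spec(B_0/I_n)$ lifts to an $I_n$-complete admissible $B$-algebra $B(U)$. By flat descent on homotopy groups, $U\mapsto B(U)$ is a pro-\'etale sheaf.

Fix $n\geq1$. Let $E$ be the Lubin-Tate spectrum of the Honda formal group of height $n$ over $\mb F_{p^n}$, and let $X_E=\Spf(E_0)$. For a $K(n)$-local admissible $B$, let $G=G_B$, $X=\Spf(B_0)$ with the $I_n$-adic topology, and $Y=\Spec(B_0/I_n)$. Maps $E\to B$ correspond to identifications of $G|_Y$ with the Honda group \cite[5.0.2]{Lurie}. So $B$ becomes an $E$-algebra on a pro-\'etale cover of $Y$, for example on $L_{K(n)}(E\otimes B)$.

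The scheme $\Sub_k(G)$ of subgroups of order $p^k$ is finite locally free over $X$, and its ring of functions is $B^0(B\Sigma_{p^k})$ modulo transfers \cite{Strickland}. To a point $x\in X(S)$ and a finite locally free subgroup $H\subset G_x$, the total power operations on $B^0$ and $B^0(\mb{CP}^\infty)$ attach a point $x/H\in X(S)$ and an isogeny
\[
\pi_H\co G_x\to G_{x/H}
\]
with kernel $H$ \cite{AHS,Rezk}. This {\em isogeny structure} is transitive in $H$ and natural for $E_\infty$ maps. It satisfies the {\em Frobenius congruence}: if $p=0$ on $S$ and $H$ is the kernel of Frobenius, then $x/H$ is the Frobenius of $x$ and $\pi_H$ is the relative Frobenius. The references treat $E$-algebras, and the general case follows by naturality and descent. A map of formal groups between admissible rings is {\em compatible at height $n$} if it preserves the isogeny structures of the $K(n)$-localizations.

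Let $\cS_k$ be the ring of functions on $\Sub_k(G_E)$. The sum of the $E_0$-linear duals of the $\cS_k$ is a graded ring $\Gamma$, and the isogeny structure of an $E$-algebra $B$ amounts to an action of $\Gamma$ on $B_0$. We use the following facts.
\begin{itemize}
\item[(P1)] $\Gamma$ is generated over $E_0$ by its weight one part \cite{RezkKoszul}.
\item[(P2)] The ring $\pi_0$ of a $K(n)$-local $E$-algebra is an algebra over a monad $\mb T$. Suppose $M$ is the $K(n)$-localization of a free $E$-module on even generators. Then so is the free $K(n)$-local $E$-algebra $\mb PM$, and $\pi_0\mb PM$ is the completion of $\mb T(\pi_0M)$, a completed polynomial ring \cite{Strickland,Rezk}.
\item[(P3)] The $p$-torsion-free $\mb T$-algebras are equivalent to the $p$-torsion-free $\Gamma$-algebras satisfying the Frobenius congruence \cite{Rezk}.
\item[(P4)] If $\kappa$ is a perfect field over $\mb F_{p^n}$, any $E_0$-algebra map from a $\mb T$-algebra to $\kappa$ lifts to a map to the Lubin-Tate ring of $\kappa$ \cite{BSY,RezkCofree}.
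\end{itemize}

\begin{lem}
\label{lem:regular}
A regular $B$ is admissible, and each ring $B_0/I_n$ is regular.
\end{lem}

\begin{proof}
Let $y\in\Spec(B_0/p)$ have height $n$. The completed strict henselization of $B$ at $y$ is a $K(n)$-local $E$-algebra. By (P4), its $\pi_0$ has a local $E_0$-algebra map to a Lubin-Tate ring, in which $p,v_1,\ldots,v_{n-1}$ are linearly independent modulo the square of the maximal ideal. They are therefore part of a regular system of parameters at $y$. The height is bounded because $B_0$ is Noetherian.
\end{proof}

In particular, if $B$ is regular then so are $B^o$, $B^c$ and $B^\partial$.

Return to a $K(n)$-local admissible $B$. An {\em isogeny module} on $X$ is an $I_n$-adically complete, $p$-torsion-free $B_0$-module $N$ with natural and transitive structure maps $N_{x/H}\to N_x$. Over $E$, this is a $B_0$-module in $\Gamma$-modules. Examples are $\cO=B_0$, and $\omega$ with the maps $\pi_H^*$.

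Write $a$ for the map $\pi_H^*\co\omega_{x/H}\to\omega_x$ over $\Sub_1(G)$. It divides $p$, since $\pi_H$ divides $[p]$. Its zero scheme is the {\em Frobenius locus}, where $p=0$ and $H$ is the kernel of Frobenius; this is a copy of $\Spf(B_0/p)$. Restricting the structure map of $N$ to this locus gives a Frobenius-linear endomorphism $\Phi$ of $N/p$. Note that $\Phi=0$ on $\omega\otimes N$, and conversely we have the following.

\begin{lem}
\label{lem:divide}
If $M$ is an isogeny module with $\Phi=0$, then $\omega^{-1}\otimes M$ is an isogeny module.
\end{lem}

\begin{proof}
We may work over $E$. Isogenies act invertibly on $\omega[1/p]$, so $\omega^{-1}\otimes M[1/p]$ is a $\Gamma$-module. The structure map of $M$ over $\Sub_1(G)$ is divisible by $a$, so the weight one operations preserve $\omega^{-1}\otimes M$. Now apply (P1).
\end{proof}

Let $C^\bullet(N)$ be the cochain complex of the category of isogenies with coefficients in $N$. An $r$-cochain is a natural function assigning an element of $N_{x_0}$ to each chain $x_0\to\cdots\to x_r$ of isogenies $x\to x/H$. We write $H^*(N)$ for its cohomology.

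\begin{prop}
\label{prop:cohomology}
If $N$ is a finite projective isogeny module, then $C^\bullet(N)/p$ is quasi-isomorphic to the complex $1-\Phi\co N/I_n\to N/I_n$. Hence $H^s(N)=0$ for $s\geq2$, and $H^*(\omega^k\otimes N)=0$ for $k\geq1$.
\end{prop}

\begin{proof}
In characteristic $p$, Frobenius is an endofunctor of the category of isogenies. By the congruence, relative Frobenius is a natural transformation to it from the identity. The induced endomorphism $\phi$ of $C^\bullet(N)/p$ is therefore chain homotopic to the identity.

Restrict cochains to the locus where $I_n=0$ and every isogeny is a power of Frobenius. This maps $C^\bullet(N)/p$ onto the cochain complex of the monoid $\mb N$ acting on $N/I_n$ through $\Phi$, which is quasi-isomorphic to the stated complex. The homotopy is compatible with restriction, so it preserves the kernel.

The group $C^r(N)/p$ is a product, over the degrees of the isogenies, of finite projective modules on the formal schemes of chains. On each factor $\phi$ is Frobenius-linear, and the kernel of restriction is the submodule generated by an ideal of definition. So $\phi$ is topologically nilpotent on the kernel. Thus $1-\phi$ is both invertible and nullhomotopic there, and the kernel is acyclic. The last assertions follow because $C^\bullet(N)$ is $p$-complete and $p$-torsion-free.
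\end{proof}

Call a finite projective $N$ {\em unit-root} if the linearization of $\Phi$ is invertible on $N/I_n$. All of its structure maps are then invertible. Over a $w$-contractible $U\to Y$, the map $1-\Phi$ is surjective and $N/I_n$ has locally a basis of fixed vectors. By the proposition these lift to $H^0(N)$. Hence a unit-root module has the form $T\otimes\cO$ for a lisse $\mb Z_p$-sheaf $T$ on $Y$, recovered as the sheaf $H^0(N)$.

\section{Canonical coordinates}
\label{sec:coords}

We keep $n$ fixed. Over $E$, let $\psi\in\Gamma$ be the operation $x\mapsto x/G[p]$. By our choice of $E$, it is the identity on $X_E$ and its isogeny is $[p]$. So $\psi$ is $E_0$-linear and commutes with all other operations.

\begin{lem}
\label{lem:coords}
Let $B$ be a $K(n)$-local admissible $E$-algebra, and let $Z=\Spf(B_0\pow{t_1,\ldots,t_e})$. Suppose that the action of $\Gamma$ on $B_0$ extends to $B_0\pow{t_1,\ldots,t_e}$, satisfying the Frobenius congruence and preserving the ideal $\mathfrak a=(t_1,\ldots,t_e)$. Write $\mathfrak a/\mathfrak a^2=\omega\otimes N$ by lemma~\ref{lem:divide}. Then for each $\eta\in H^0(N)$ there is a unique pointed map $q\co Z\to G$ over $X$ with derivative $\eta$ such that $q(z/H)=\pi_H(q(z))$ for all $H$.
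\end{lem}

\begin{proof}
First invert $p$. The logarithm of $G$ identifies pointed maps with elements $\ell$ of $\lim_m(\omega^{-1}\otimes\mathfrak a/\mathfrak a^m)[1/p]$, and the equation says that $\ell$ is invariant under $\Gamma$. The graded pieces are $M_m[1/p]$, where $M_m=\omega^{m-1}\otimes\Sym^mN$. For $m\geq2$ the action of $\psi$ on $M_m$ is divisible by $p$, so $\psi-1$ is bijective on $M_m[1/p]$ and on $M_m\otimes\cS_k[1/p]$. There is therefore a unique $\psi$-invariant $\ell$ lifting $\eta$. Its image under the structure map over $\cS_k$ and the element $\ell\otimes1$ are both $\psi$-invariant lifts of $\eta\otimes1$, so they are equal. This gives a unique rational solution $q$.

Suppose $q$ is integral modulo $\mathfrak a^m$, with $m\geq2$. Modulo $\mathfrak a^{m+1}$ write $q=q'+c$, with $q'$ integral and $c\in M_m[1/p]$. Over $\Sub_1(G)$ the equation reads
\[
\pi_H(q'(z))-q'(z/H)=a\cdot(\rho(c)-c),
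\]
where $\rho$ is the structure map of $M_m$. The left side is integral. It vanishes on the Frobenius locus by the congruence, so it is divisible by $a$. Thus $\rho(c)-c$ is integral. If $c=p^{-j}c_0$ with $j\geq1$ and $c_0\in M_m$, then $\rho(c_0)\equiv c_0$ modulo $p$. Restricting to the Frobenius locus, where $\rho$ vanishes, we find $c_0\in pM_m$. Hence $c$ is integral.
\end{proof}

Call $B$ {\em smooth} if it is $B'(U)$ for a $K(n)$-local regular $B'$. If $B$ is a smooth $E$-algebra, then $X\to X_E$ is formally smooth by lemma~\ref{lem:regular}. Its module of relative differentials $\Omega$ is finite projective, with $\Omega/I_n=\Omega^1_Y$. The dual of $\Omega$ consists of the tangent vectors along which $G$ is constant, so $\Omega$ does not depend on the $E$-algebra structure and is defined for every smooth $B$. Differentiating $x\mapsto x/H$ makes $\Omega$ an isogeny module, with $\Phi=0$ because Frobenius has derivative zero. By lemma~\ref{lem:divide},
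\[
N_B=\omega^{-1}\otimes\Omega
\]
is an isogeny module.

\begin{defn}
A smooth $B$ is {\em nondegenerate} if $N_B$ is unit-root. A versal $\mb G$ on $X$ with formal part $G_B$ is {\em adapted} to $B$ if each $\pi_H$ extends naturally to an isogeny $\mb G_x\to\mb G_{x/H}$ with kernel $H$, which is a power of the relative Frobenius whenever $\pi_H$ is.
\end{defn}

\begin{thm}
\label{thm:adapted}
\begin{enumerate}
\item[(a)] A smooth $B$ has an adapted $p$-divisible group if and only if it is nondegenerate.
\item[(b)] Let $\mb G$ and $\mb G'$ be adapted to $B$ and $B'$. A map of formal groups $(f,\alpha)$ from $B$ to $B'$ is compatible at height $n$ if and only if $\alpha$ extends to a homomorphism $f^*\mb G\to\mb G'$. The extension is unique, and it is an isomorphism if $f$ is formally \'etale.
\end{enumerate}
\end{thm}

\begin{proof}
The uniqueness in (b) makes both statements local for the pro-\'etale topology. So we may work over $E$ and assume that all lisse sheaves are constant.

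Suppose $B$ is nondegenerate, with $N_B=T\otimes\cO$ of rank $d$. Let $D$ be the formal neighborhood of the diagonal in $X\times_{X_E}X$. Through the first projection it is a formal disc over $X$ with conormal module $\Omega$. Lemma~\ref{lem:coords} gives a map $q\co D\to\Hom(T,G)$, which is an isomorphism of discs over $X$ because it is one on conormal modules. Uniqueness, applied on the triple product, gives $q(x,y)+q(y,z)=q(x,z)$. The formula $q(x,g\cdot x)=g$ therefore defines a free action of $\Hom(T,G)$ on $X$ over $X_E$, and
\begin{equation}
\label{eq:equivariance}
(g\cdot x)/H=\pi_H(g)\cdot(x/H).
\end{equation}
In particular $\psi(g\cdot x)=pg\cdot\psi(x)$.

Modulo $I_n$, the map $\psi^k\co X\to X$ is the $nk$-th power of the Frobenius of $Y$. Since $X$ is flat over $X_E$, the map $\psi^k$ is finite locally free of degree $p^{nkd}$. It is invariant under the free action of $\Hom(T,G[p^k])$, a group of the same order, and so it is a torsor under that group. Hence
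\[
X_\infty=\lim{}_\psi X\to X
\]
is a torsor under $\Hom(T,T_pG)$. Let $\mb G$ be the corresponding extension of $T\otimes\mb Q_p/\mb Z_p$ by $G$.

The group $\Hom(T,\widetilde G)$ acts on $X_\infty$, covering the action on $X$. It follows that $\mb G_{g\cdot x}\cong(\mb G_x)^g$. Given $S_1\subset S$ and a deformation of the formal part, the lifts of an $S_1$-point of $X$ inducing that deformation form a torsor under $\Hom(T,\ker(G(S)\to G(S_1)))$. By (ST), $\mb G$ is versal. By (\ref{eq:equivariance}), the map $x\mapsto x/H$ induces a map of torsors over $\pi_H$. This extends $\pi_H$ to an isogeny which is the identity on $T$, and which is the relative Frobenius when $x\mapsto x/H$ is Frobenius. So $\mb G$ is adapted.

Conversely, let $\mb G$ be adapted, with \'etale Tate module $T$. Versality and (ST) define an action of $\Hom(T,G)$ by $\mb G_{g\cdot x}=(\mb G_x)^g$, and identify $D$ with $X\times\Hom(T,G)$. Equation (\ref{eq:equivariance}) holds because $\mb G^g/H=(\mb G/H)^{\pi_H(g)}$. So $N_B=T\otimes\cO$, which proves (a). By the uniqueness in lemma~\ref{lem:coords}, this action is the one constructed above.

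We claim that $\mb G$ is also the group constructed above. A point $(x_k)$ of $X_\infty$ gives isogenies $\mb G_{x_k}\to\mb G_{x_0}$ which are $p^k$ on $G$ and the identity on $T$. The image of $\mb G_{x_k}[p^k]$ is a splitting of $\mb G_{x_0}[p^k]$. By the formula for $\mb G^g$, replacing $x_k$ by $g\cdot x_k$ with $g\in\Hom(T,G[p^k])$ adds $g$ to this splitting. So $X_\infty$ is the torsor of splittings of $\mb G$, as claimed.

For (b), regard $f$ as a map $X'\to X$. If $(f,\alpha)$ is compatible, then $df\co f^*N_B\to N_{B'}$ is a map of isogeny modules and so gives a map $T\to T'$. Uniqueness in lemma~\ref{lem:coords} shows that $f(g\cdot x)=(g\circ df)\cdot f(x)$. The map $X'_\infty\to X_\infty$ is then equivariant, which identifies $f^*\mb G$ with the pullback of the extension $\mb G'$ along $T\to T'$. This is the required homomorphism. It is an isomorphism if $df$ is.

Any homomorphism $\beta$ extending $\alpha$ likewise exhibits $f^*\mb G$ as a pullback of $\mb G'$ along a map $\beta_T\co T\to T'$. Pullback commutes with pushout along $\pi_H$, so $f(x/H)=f(x)/H$ by versality, and $(f,\alpha)$ is compatible. Similarly $f(g\cdot x)=(g\circ\beta_T)\cdot f(x)$, so $\beta_T=df$. Two extensions of $\alpha$ thus differ by a map from an \'etale to a formal $p$-divisible group. Such a map vanishes over the reduced scheme $Y'$, and hence vanishes by rigidity.
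\end{proof}

\begin{prop}
\label{prop:lurieadapted}
For a versal pair $(R,\mb G)$, the group $\mb G$ is adapted to $B=L_{K(n)}L(R,\mb G)$.
\end{prop}

\begin{proof}
Modulo a nilpotent ideal, a subgroup $H$ of order $p^k$ is the kernel of the $k$-th power of Frobenius. So $\mb G_x/H$ deforms a Frobenius pullback of $\mb G_x$, and by versality it is classified by a point of $X$. We must show that this point is $x/H$, with isogeny $\pi_H$.

Let $E'$ be the Lubin-Tate spectrum of $G$ over the perfection $Y^{\rm perf}$ \cite[5.0.2]{Lurie}. It carries an oriented $p$-divisible group, namely the sum of its Quillen $p$-divisible group \cite[\S4.6]{Lurie} and the lift of the \'etale quotient of $\mb G$. This deforms $\mb G|_{Y^{\rm perf}}$, whose connected-\'etale sequence splits. Versality and theorem~\ref{thm:lurie} give an $E_\infty$ map $B\to E'$, and hence a map $\tau\co\Spf(E'_0)\to X$ preserving isogeny structures, with $\tau^*\mb G$ split. For a point $x$ of $\Spf(E'_0)$, both $\mb G_{\tau(x/H)}$ and $\mb G_{\tau(x)}/H$ are the split deformation with formal part $G_x/H$. So the assertion holds after pullback along $\tau$. But $\tau$ is faithfully flat, since $Y$ is regular and both sides are Landweber exact.
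\end{proof}

\section{Mapping spaces}
\label{sec:maps}

For a $p$-divisible group $\mb G$ over a $p$-complete ring $C$, let
\[
\Lambda=\underline{\Hom}(\mb G,\mb Q_p/\mb Z_p),
\]
a pro-\'etale sheaf on $\Spec(C/p)$, with cohomology $H^*(C,\Lambda)$. It is the limit of the \'etale sheaves $\Lambda/p^k=\underline{\Hom}(\mb G[p^k],\mb Z/p^k)$, which commute with base change because $\mb G[p^k]$ is finite. Where the formal height is constant, $\Lambda$ is the dual of $T$. By duality $\Lambda=\underline{\Hom}(\mu_{p^\infty},\mb G^\vee)$, and differentiation gives a map $\lambda\co H^0(C,\Lambda)\to\Lie(\mb G^\vee)$. There is an Artin-Schreier sequence
\begin{equation}
\label{eq:as}
0\to\Lambda/p\to M\xrightarrow{1-F}M\to0,
\end{equation}
where $M=\Lie(\mb G^\vee)/p$ and $F$ is its $p$-th power map. As $R\Gamma(C,\Lambda)$ is derived $p$-complete, $H^i(C,\Lambda)=0$ for $i\geq2$ and $H^1(C,\Lambda)/p={\rm coker}(1-F)$.

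\begin{lem}
\label{lem:lambda}
Let $B$ be admissible and $I_n$-complete, with $\mb G$ defined over $B_0$. Then $H^*(B_0,\Lambda)$ can be computed on $\Spec(B_0/I_n)$, and the square (\ref{eq:fracture}) gives a Mayer-Vietoris sequence for it. The maps
\[
H^1(B_0,\Lambda)\to H^1(B_0^c,\Lambda),\qquad H^1(B_0^o,\Lambda)\to H^1(B^\partial_0,\Lambda)
\]
are surjective.
\end{lem}

\begin{proof}
All of this can be checked modulo $p$. The map $1-F$ is bijective on $I_nM$, which gives the first statement. The second follows by tensoring the sequence (\ref{eq:fracture}) with $M$. The first surjection holds because $M/I_n\to M/I_{n+1}$ is onto. For the other, let $\overline M=M/I_n$, and let $\overline M{}^\wedge$ be its $v_n$-adic completion. Every element of $\overline M{}^\wedge[v_n^{-1}]$ is the sum of an element of $\overline M[v_n^{-1}]$ and an element of $I_{n+1}\overline M{}^\wedge$, and $1-F$ is bijective on the latter.
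\end{proof}

\begin{thm}
\label{thm:maps}
Let $A=L(R,\mb G)$, let $B$ be admissible and $I_r$-complete, and let $\xi=(f,\alpha)$ be a map of formal groups from $A$ to $B$. The space $\cF(B)$ of $E_\infty$ maps $A\to B$ inducing $\xi$ is nonempty if and only if $\xi$ is compatible at every height $n\geq r$.

In that case $\cF(B)$ is connected. For any basepoint, the pro-\'etale sheaf $U\mapsto\cF(B(U))$ on $\Spec(B_0/p)$ is the Eilenberg-Mac Lane sheaf $K(\Lambda,2)$, where $\Lambda$ is formed from $f^*\mb G$.
\end{thm}

\begin{proof}
Compatibility is clearly necessary, so we assume it. An element of $\pi_2\cF(B)$ gives a map $A\to B^{S^2}$, and so a derivation $R\to\omega$. By (\ref{eq:ks}) we obtain a natural map
\[
\delta\co\pi_2\cF(B)\to\Der(R,\omega)\cong\Lie(f^*\mb G^\vee).
\]

{\em Step 1: $B$ is a $K(n)$-local $E$-algebra.} Let $A'=L_{K(n)}(E\otimes A)$. By (P3), $\xi$ amounts to a map of $\mb T$-algebras $A'_0\to B_0$, and $\cF(B)$ is the space of $E$-algebra maps $A'\to B$ inducing it. By proposition~\ref{prop:lurieadapted} and theorem~\ref{thm:adapted}, $A'$ is nondegenerate. Let $N$ be the pullback of $N_{A'}$ to $B_0$.

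As $A'_0$ is complete and $I_n$ acts regularly, it is a completed free $E_0$-module, and (P2) applies. Resolve $A'$ by the free algebras $\mb P^{s+1}A'$, and put $P_s=\pi_0\mb P^{s+1}A'$ and $V_s=\pi_0\mb P^sA'$. Then $\cF(B)$ is the totalization of the cosimplicial space $Z^\bullet$, where $Z^s$ is the component of $\Map_E(\mb P^{s+1}A',B)$ given by $P_s\to A'_0\to B_0$. We have $\pi_tZ^s=\Hom_{E_0}(V_s,\pi_tB)$, which vanishes for odd $t$.

Let $N_s$ be the completed pullback to $B_0$ of $\omega^{-1}\otimes\widehat\Omega_{P_s/E_0}$. It is an isogeny module by lemma~\ref{lem:divide}. For any isogeny module $M$, the square-zero extension $B_0\oplus(\omega\otimes M)$ satisfies the Frobenius congruence and so is a $\mb T$-algebra. Since $P_s$ is a completed free $\mb T$-algebra, (P3) gives
\begin{equation}
\label{eq:free}
\Hom_\Gamma(N_s,M)\cong\Hom_{E_0}(V_s,\omega\otimes M),
\end{equation}
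where the left side denotes maps of isogeny modules. In particular, the cosimplicial group $\pi_{2k}Z^\bullet$ is $\Hom_\Gamma(N_\bullet,\omega^{k-1})$.

The forgetful functor from isogeny modules to complete $p$-torsion-free $B_0$-modules has the right adjoint $Q=\Hom_{E_0}(\Gamma,-)$. Consider the double complex
\[
\Hom_\Gamma(N_s,Q^{j+1}M)=\Hom_{B_0}(N_s,Q^jM).
\]
The cobar resolution $M\to Q^{\bullet+1}M$ is contractible on underlying modules. So by (\ref{eq:free}), the cohomology in the $j$ direction is $\Hom_\Gamma(N_s,M)$, in degree zero. On the other hand, $P_\bullet/I_n$ is a polynomial resolution of $A'_0/I_n$, whose cotangent complex is a projective module. The augmented complex $N_\bullet\to N$ is thus contractible modulo $I_n$. It consists of completed projective modules, so it is contractible. The cohomology in the $s$ direction is therefore $\Hom_{B_0}(N,Q^jM)$, in degree zero.

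This last group consists of natural functions on chains $x_0\to\cdots\to x_j$ with values in $\Hom(N_{x_j},M_{x_0})$. Since the structure maps of $N$ are invertible, these groups form the complex $C^\bullet(N^\vee\otimes M)$. We conclude that
\[
\pi^s\pi_{2k}Z^\bullet=H^s(\omega^{k-1}\otimes N^\vee).
\]
By proposition~\ref{prop:cohomology}, this vanishes unless $k=1$ and $s\leq1$. The obstructions to existence and uniqueness of a point in the totalization lie in $\pi^{t+1}\pi_t$ and $\pi^t\pi_t$ \cite{Bousfield}. So $\cF(B)$ is nonempty and connected, and its only homotopy groups are $\pi_1=H^1(N^\vee)$ and $\pi_2=H^0(N^\vee)$. The first vanishes if $Y$ is $w$-contractible.

The map (\ref{eq:ks}) identifies $N$ with the quotient $T\otimes\cO$ of $f^*\omega_{\mb G^\vee}$ coming from the \'etale quotient of $\mb G$. By its naturality for isogenies, this is an isomorphism of isogeny modules. Hence $\delta$ and $\lambda$ are injective with the same image, and they identify $\pi_2\cF(B)$ with $H^0(B_0,\Lambda)$.

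{\em Step 2: $B$ is $K(n)$-local.} By step 1, the sheaf $U\mapsto\cF(B(U))$ on $Y$ is locally nonempty, and its only nontrivial homotopy sheaf is $\pi_2=\Lambda$. It is thus a $2$-gerbe banded by $\Lambda$, classified by an element of $H^3(Y,\Lambda)=0$ \cite[\S7.2.2]{HTT}. So it has a section, and any section identifies it with $K(\Lambda,2)$. Hence $\cF(B)$ is connected and $2$-truncated, with
\[
\pi_i\cF(B)=H^{2-i}(B_0,\Lambda).
\]
A pointed map of Eilenberg-Mac Lane sheaves is determined by its effect on $\pi_2$. These identifications are therefore natural for maps of $K(n)$-local admissible $A$-algebras.

{\em Step 3: the general case.} We prove the following by descending induction on $r$, starting with $B=0$.
\begin{enumerate}
\item[(i)] $\cF(B)$ is nonempty, connected and $2$-truncated.
\item[(ii)] $\delta$ and $\lambda$ are injective and have the same image.
\item[(iii)] If $H^1(B_0,\Lambda)=0$, then $\pi_1\cF(B)=0$.
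\end{enumerate}
The square (\ref{eq:fracture}), with $n=r$, gives
\[
\cF(B)=\cF(B^o)\times_{\cF(B^\partial)}\cF(B^c).
\]
The three terms are nonempty, connected and $2$-truncated, by step 2 and induction. The map $\pi_1\cF(B^o)\to\pi_1\cF(B^\partial)$ is onto by lemma~\ref{lem:lambda}. This proves (i). The groups $\pi_2\cF(B)$, $H^0(B_0,\Lambda)$ and $\Lie(f^*\mb G^\vee)$ are each the pullback of the corresponding three groups, which proves (ii).

Suppose $H^1(B_0,\Lambda)=0$. By lemma~\ref{lem:lambda} and induction, $\pi_1\cF(B^c)=0$. The Mayer-Vietoris sequence for $\Lambda$ shows that $\pi_2\cF(B^o)\times\pi_2\cF(B^c)\to\pi_2\cF(B^\partial)$ is surjective, and that $\pi_1\cF(B^o)\to\pi_1\cF(B^\partial)$ is injective. This proves (iii).

Finally, choose a point of $\cF(B)$, and apply (i)--(iii) with $r=1$ to the rings $B(U)$ for $U$ over $\Spec(B_0/p)$. Since $H^1(U,\Lambda)=0$ for $w$-contractible $U$, the only nontrivial homotopy sheaf is $\pi_2=\Lambda$.
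\end{proof}

\section{The Jacobian}
\label{sec:jacobian}

Let $A$ be regular, with $R=A_0$. By lemma~\ref{lem:regular}, $\Omega^1_{R/p}$ is projective. Write $h-1$ for its rank, which is locally constant, and $K$ for its determinant. On the stratum of height $n$ the module of differentials has rank $h-n$, so the height is at most $h$. For $A=L(R,\mb G)$, equation (\ref{eq:ks}) shows that $h$ is the height of $\mb G$.

At height $1$ there is a unique subgroup $H$ of order $p$, and $x\mapsto x/H$ is a Frobenius lift $\varphi$ on $\pi_0L_{K(1)}A$. The reduction of $d\varphi/p$ is a Frobenius-linear endomorphism of $\Omega^1_{R/p}[v_1^{-1}]$. We define
\[
J(A)=v_1^h\cdot\det(d\varphi/p),
\]
a section of $(\omega^h\otimes K^{-1})^{p-1}$ over the locus where $v_1$ is invertible. It is natural for localization, completion and strict henselization.

\begin{prop}
\label{prop:jacobian}
The section $J(A)$ extends to $\Spec(R/p)$ and is not a zero divisor. It is nonzero at a point $y$ of height $n$ if and only if the linearization of $\Phi$ on $N_{L_{K(n)}A}$ is invertible at $y$. In particular, it is nonzero at every point of height $h$.
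\end{prop}

\begin{proof}
Let $a$ be the derivative of $\pi_H$ at height $1$. Then $p=aa'$, where $a'$ is the derivative of the dual isogeny and reduces to $v_1$ modulo $p$. Hence
\[
J(A)=v_1\cdot\det(d\varphi/a),
\]
where $d\varphi/a$ is the operator $\Phi$ on $\omega^{-1}\otimes\Omega^1_{R/p}[v_1^{-1}]$.

First let $A=L(R,\mb G)$. The map (\ref{eq:ks}) identifies $\omega^{-1}\otimes\Omega^1_{R/p}$ with $\omega_{\mb G^\vee}/p$. By proposition~\ref{prop:lurieadapted} and the naturality of (\ref{eq:ks}), $d\varphi/a$ is inverse to the map $\omega_{\mb G^\vee}\to\omega_{\mb G^\vee}^{(p)}$ induced by the Frobenius of $\mb G$. The determinant of that map is the Hasse invariant of $\mb G^\vee$. This is a unit multiple of the Hasse invariant $v_1$ of $\mb G$ \cite[\S2]{Fargues}; both are the determinant of the map from the sum of the Hodge and conjugate filtrations to the Dieudonn\'e module. So $J(A)$ extends to a nowhere vanishing section. This applies in particular to $A=E$.

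Now let $A$ be arbitrary and let $y$ have height $n$. By faithful flatness we may replace $A$ by its completed strict henselization at $y$, and so assume that $A$ is a $K(n)$-local $E$-algebra. There is an exact sequence
\[
0\to\widehat\Omega_{E_0}\otimes_{E_0}R\to\widehat\Omega_R\to\Omega\to0.
\]
After $K(1)$-localization it is preserved by $d\varphi$, since $E\to A$ is an $E_\infty$ map. By naturality of the total power operation, $\varphi$ and its isogeny are obtained from the height $n$ isogeny structure by base change along
\begin{equation}
\label{eq:canonical}
\cO(\Sub_1(G))=A^0(B\Sigma_p)/{\rm tr}\to(L_{K(1)}A)^0(B\Sigma_p)/{\rm tr}=\pi_0L_{K(1)}A.
\end{equation}
Modulo $p$ this map factors through the Frobenius locus. So $d\varphi/a$ acts on the quotient $\omega^{-1}\otimes\Omega$ by the operator $\Phi$ of $N_A$, which is defined over all of $R/p$. Taking determinants,
\[
J(A)=J(E)\cdot\det\Phi.
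\]
As $J(E)$ is a unit, $J(A)$ extends over $y$, and it vanishes there exactly when $\det\Phi$ does. If $n=h$ then $N_A=0$ and there is no condition.

The generic points of $\Spec(R/p)$ have height $1$. At such a point choose a $p$-basis $z_i$, and write $\varphi(z_i)=z_i^p+p\theta_i$. The form $\bigwedge(z_i^{p-1}dz_i+d\theta_i)$ differs by an exact form from $\bigwedge z_i^{p-1}dz_i$, which is not exact. So $\det(d\varphi/p)\neq0$ there.
\end{proof}

\begin{thm}
\label{thm:main}
Let $A$ be a regular even periodic $E_\infty$ ring, with $R=\pi_0A$. The following are equivalent.
\begin{enumerate}
\item[(a)] The section $J(A)$ is nowhere zero.
\item[(b)] There is a versal $\mb G$ over $R$ with formal part $G_A$, and an equivalence $L(R,\mb G)\simeq A$ inducing the identity on $R$ and $G_A$.
\end{enumerate}
\end{thm}

\begin{proof}
We saw in the preceding proof that (b) implies (a). We prove the converse for $I_n$-complete $A$ by descending induction on $n$; the case $n=1$ is the theorem.

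By induction $A^c\simeq L(A_0^c,\mb G^c)$. By proposition~\ref{prop:jacobian}, $A^o$ is nondegenerate, so theorem~\ref{thm:adapted}(a) provides an adapted group $\mb G^o$ over $A_0^o$. The pullbacks of $\mb G^o$ and $\mb G^c$ to $A^\partial_0$ are both adapted to $A^\partial$: the first by naturality, and the second by proposition~\ref{prop:lurieadapted}. By theorem~\ref{thm:adapted}(b), they are isomorphic by a unique isomorphism that is the identity on formal parts.

Modulo each power of $I_n$, the rings $A^o_0$ and $A^c_0$ are the localization of $R$ away from $I_{n+1}$ and its completion along $I_{n+1}$. Finite projective modules glue along such a cover, compatibly with tensor products \cite[Tag 05ES]{Stacks}. Hence so do $p$-divisible groups and their homomorphisms. Passing to the limit, we obtain a $p$-divisible group $\mb G$ over $R$ with formal part $G_A$. It is versal, since (\ref{eq:ks}) is invertible at every closed point.

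For each $m\geq n$, the group $\mb G$ is adapted to $L_{K(m)}A$ by construction, and to $L_{K(m)}L(R,\mb G)$ by proposition~\ref{prop:lurieadapted}. By theorem~\ref{thm:adapted}(b), the identity of $(R,G_A)$ is compatible at height $m$. Theorem~\ref{thm:maps} lifts it to a map $L(R,\mb G)\to A$, which is an isomorphism on homotopy groups.
\end{proof}

\begin{cor}
\label{cor:local}
Every regular $A$ is given by Lurie's theorem on the complement of the divisor $J(A)=0$.

Let $R$ be a $p$-complete regular Noetherian ring with $R/p$ $F$-finite, and let $G$ be a formal group over $R$. Suppose that $G$ has height $1+\dim(\Omega^1_{R/p}\otimes\kappa(y))$ at a point $y$ of $\Spec(R/p)$. Then $G$ is the formal group of an even periodic $E_\infty$ ring on some Zariski neighborhood of $y$ in $\Spf(R)$ if and only if it is the formal part of a versal pair on some such neighborhood.
\end{cor}

\begin{proof}
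Combine theorems~\ref{thm:lurie} and~\ref{thm:main} with proposition~\ref{prop:jacobian}.
\end{proof}

Define a {\em morphism} of versal pairs $(R,\mb G)\to(R',\mb G')$ to be a ring map $f\co R\to R'$ with a homomorphism $f^*\mb G\to\mb G'$ that is an isomorphism on formal parts. The heights of $\mb G$ and $\mb G'$ may differ.

\begin{thm}
\label{thm:category}
The construction $L$ is an equivalence from the category of versal pairs to the full subcategory of the homotopy category of $E_\infty$ rings spanned by the regular $A$ with $J(A)$ nowhere zero.
\end{thm}

\begin{proof}
Essential surjectivity is theorem~\ref{thm:main}. Let $B=L(R',\mb G')$. By theorem~\ref{thm:maps}, homotopy classes of maps $L(R,\mb G)\to B$ are the same as maps of formal groups $(f,\alpha)$ that are compatible at all heights. By theorem~\ref{thm:adapted}(b), this means that $\alpha$ extends to a homomorphism over each $\pi_0L_{K(n)}B$. These extensions glue to a unique homomorphism over $R'$, by descending induction on the squares (\ref{eq:fracture}). At each stage the two restrictions to $B_0^\partial$ agree, by the uniqueness in theorem~\ref{thm:adapted}(b).
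\end{proof}

\begin{exam}
The divisor need not be empty. For $KU_p\pow q$ with $\varphi(q)=q^p$, the section $J$ is a unit times $q^{p-1}$, which vanishes at the cusp. For the completed group ring $E[\mb Z]$ with $n\geq2$, it is a unit times $v_1$.
\end{exam}

\begin{exam}
Let $\cX$ be a connected smooth proper formal curve of genus $g$ over the Witt ring of an algebraically closed field. Suppose its structure sheaf is $\pi_0$ of a sheaf of even periodic $E_\infty$ rings of finite height. By lemma~\ref{lem:regular}, $v_1$ has simple zeros, so the number of points of height $2$ is $s=(p-1)\deg\omega$. The divisor of $J$ has degree $2s-(p-1)(2g-2)$. Hence
\[
s\geq(p-1)(g-1),
\]
with equality if and only if the sheaf is locally the one associated to a versal $p$-divisible group on $\cX$. The case of equality is the familiar count of supersingular points on a Shimura curve.
\end{exam}

\section{Moduli of realizations}
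\label{sec:moduli}

We first show that, for a regular target, the conditions in theorem~\ref{thm:maps} reduce to a single one.

\begin{lem}
\label{lem:heightone}
Let $A$ be admissible and $B$ regular. A map of formal groups from $A$ to $B$ that is compatible at height $1$ is compatible at all heights.
\end{lem}

\begin{proof}
Fix $n$. We may replace $B$ by a factor of $L_{K(n)}B$, and so assume that $B$ is $K(n)$-local with $Y$ connected. By (P1) it suffices to compare the two points $f(x/H)$ and $f(x)/H$, and their isogenies, over the ring $C=\cO(\Sub_1(G_B))$. By naturality of the total power operation, they agree after base change along the map $C\to\pi_0L_{K(1)}B$ of (\ref{eq:canonical}). It remains to see that this map is injective.

The function $a$ is a nonzerodivisor in the Jacobson radical of $C$, and $C/a=B_0/p$ is regular with connected spectrum. So $C$ is a regular domain. It is finite over $B_0$, and $B_0$ injects into $\pi_0L_{K(1)}B$ by Landweber exactness. The kernel therefore meets $B_0$ trivially, and so it is zero.
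\end{proof}

Let $\cX$ be a formal Deligne-Mumford stack over $\mb Z_p$ with a $p$-divisible group $\mb G$, such that $(R,\mb G)$ is a versal pair for each affine \'etale $U=\Spf(R)\to\cX$. We write $L(U)=L(R,\mb G)$. A {\em realization} is an \'etale sheaf of $E_\infty$ rings on $\cX$, even periodic on affines, with an identification of its $\pi_0$ and its formal group with $\cO_\cX$ and $G$. These form a space $\Real(\cX)$, pointed by $L$.

\begin{thm}
\label{thm:moduli}
Suppose that each connected component of $\cX$ contains a point at which $\mb G$ is connected. Then $\Real(\cX)$ is the space of sections of $K(\Lambda,3)$ over $\cX\otimes\mb F_p$. In particular,
\[
\pi_i\Real(\cX)\cong H^{3-i}(\cX\otimes\mb F_p,\Lambda).
\]
\end{thm}

\begin{proof}
Let ${\cal A}$ be a realization. Each ${\cal A}(U)$ is regular. Call a connected affine \'etale $U$ {\em good} if the identity map of formal groups from $L(U)$ to ${\cal A}(U)$ is compatible at height $1$. A map $V\to U$ of nonempty connected affines induces an injection on $\pi_0L_{K(1)}$, so $U$ is good if and only if $V$ is.

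Suppose $U$ contains a point $y$ of height $h$. Then the completed local ring at $y$ is the Lubin-Tate ring of a perfect field, and its isogeny structure at height $h$ is determined by the universal property. Theorem~\ref{thm:maps} gives a map $L(U)\to{\cal A}(U)^\wedge_y$ lifting the canonical map of formal groups. The ring $\pi_0L_{K(1)}{\cal A}(U)$ injects into $\pi_0L_{K(1)}({\cal A}(U)^\wedge_y)$, so $U$ is good. By the hypothesis on components, every $U$ is good.

By lemma~\ref{lem:heightone} and theorem~\ref{thm:maps}, ${\cal A}(U)$ lies in the component of $L(U)$ in $\Real(U)$. This component is the classifying space of the group ${\cal G}(U)$ of self-equivalences of $L(U)$ inducing the identity on formal groups. Therefore
\[
\Real(\cX)\simeq\lim_U B{\cal G}(U),
\]
where the limit is over affine \'etale $U$.

The definition of ${\cal G}$ extends to affine ind-\'etale objects $V\to U$. By the universal property of \'etale algebras, ${\cal G}(V)$ is the space of maps $L(U)\to L(V)$ inducing the canonical map of formal groups. By theorem~\ref{thm:maps}, the sheaf of groups ${\cal G}$ has underlying pointed sheaf $K(\Lambda,2)$, and so its delooping is $K(\Lambda,3)$. For affine $U$, the map from $B{\cal G}(U)$ to the sections of $K(\Lambda,3)$ over $U$ is an equivalence, because $H^3(U,\Lambda)=0$. Taking the limit proves the theorem.
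\end{proof}

\begin{cor}
\label{cor:unique}
Let $(R,\mb G)$ be a versal pair such that each component of $\Spec(R/p)$ has a point where $\mb G$ is connected. Then any even periodic $E_\infty$ ring with $\pi_0=R$ and formal group $G$ is equivalent to $L(R,\mb G)$. There is exactly one homotopy class of equivalences inducing the identity on $R$ and $G$.
\end{cor}

\begin{proof}
The groups $H^2(R,\Lambda)$ and $H^3(R,\Lambda)$ vanish.
\end{proof}

\begin{exam}
Suppose $A$ is regular and $I_2$-complete, with $J(A)$ nowhere zero. Its $p$-divisible group has formal height at least $2$ along $V(I_2)$. By the theorem of Zink and Lau, in the form given in \cite[\S3]{Lawson}, it is described Zariski locally by a display in matrix form. So, away from the divisor $J=0$, the matrix construction of \cite{Lawson} locally produces every regular spectrum concentrated in heights $2$ and above. The spectrum built there on $\mb Z[u_1,\ldots,u_{h-1}]^\wedge_{(p,u_1)}$ has a point of height $h$. By corollary~\ref{cor:unique}, it is the only $E_\infty$ ring with its formal group.
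\end{exam}

\begin{exam}
\label{ex:exotic}
Let $h=4$, and let $U$ be a connected affine \'etale neighborhood of a point of height $4$ on one of the Shimura stacks of \cite{BL}. Its special fiber is a smooth threefold. Choose a closed point $y$ of height $1$, and let $\cX=U\setminus\{y\}$. Theorem~\ref{thm:moduli} applies to $\cX$.

For the vector bundle $M$ of (\ref{eq:as}), we have $H^2(\cX\otimes\mb F_p,M)=H^3_y(M)$, and the higher cohomology vanishes. Hence
\[
H^3(\cX\otimes\mb F_p,\Lambda)/p={\rm coker}\bigl(1-F\co H^3_y(M)\to H^3_y(M)\bigr).
\]
In local coordinates, $H^3_y(M)$ is a sum of copies of the fiber of $M$, indexed by the monomials $z_1^{-i}z_2^{-j}z_3^{-k}$ with $i,j,k\geq1$. Since $y$ has height $1$, the map $F$ is bijective on this fiber, and so it multiplies the total pole order by $p$. Every nonzero element in the image of $1-F$ thus has pole order divisible by $p$, and the cokernel is infinite.

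So $\Real(\cX)$ has infinitely many components. The corresponding sheaves have the same formal group and the same power operations, and their values on any affine open are equivalent.
\end{exam}

\end{document}
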